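\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Mahler's method for arbitrary rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Mahler's method to rational self-maps of varieties of any dimension over global fields. For a solution of a linear difference system that converges along a Zariski dense orbit as fast as the heights grow, we prove that the algebraic relations among its values are preserved by the identity component of the difference Galois group. No fixed point and no power series expansion is required. As applications, we obtain Nishioka's theorem and the lifting theorem of Philippon and Adamczewski--Faverjon for general rational maps, and show that reciprocal sums of nonlinear polynomial recurrences with nonnegative coefficients are transcendental unless they telescope.
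\end{abstract}

\maketitle

\section{Introduction}

Mahler's method deals with vectors of convergent power series with algebraic coefficients that satisfy a system $f(z)=A(z)f(z^q)$, where $A$ is an invertible matrix of rational functions. Its central result is a theorem of Nishioka \cite{Ni}: if $\alpha$ is an algebraic point of the punctured unit disc whose orbit avoids the singularities of the system, then the values $f(\alpha)$ have the same transcendence degree as the functions. Philippon \cite{Ph} and Adamczewski--Faverjon \cite{AF17} showed that, moreover, every algebraic relation among the values lifts to one among the functions. For background we refer to Nishioka's book \cite{NiBook}.

At the end of their paper \cite{NS}, Nagy and Szamuely deduce the lifting theorem from Nishioka's by means of Andr\'e's solution algebras \cite{An}. The Galois theory they use is valid over general difference rings. The arithmetic input, by contrast, has been available only for special transformations. For rational maps of the line there is work of T\"opfer \cite{To}, among others. In several variables the theory was developed for monomial maps by Mahler, Kubota and Loxton--van der Poorten \cite{LvdP}, and brought to its present form by Adamczewski--Faverjon \cite{AF20} and Brechler \cite{Br}. It relies on vanishing theorems such as Masser's \cite{Ma}, which use the multiplicative structure of the orbit. For other maps, Xie \cite{Xie} has proved algebraicity criteria that yield the transcendence of products of B\"ottcher coordinates.

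In this paper we supply the arithmetic input for arbitrary rational maps. Let $K$ be a global field with algebraic closure $k$, and fix an absolute value on $k$ coming from a place of $K$. Let $\varphi$ be a rational self-map of a variety $X$ over $K$, and let $\alpha\in X(K)$ have a well-defined and Zariski dense orbit $\alpha_n=\varphi^n(\alpha)$. Consider a matrix $A\in\GL_m(K(X))$ that is defined and invertible at every $\alpha_n$. The difference Galois group $G$ of the system
\begin{equation}\label{system}
f(x)=A(x)f(\varphi(x))
\end{equation}
acts on the fibre over $\alpha$, and so becomes a subgroup of $\GL_m$ (see Section 3). Write $G^\circ$ for its identity component and $h$ for the logarithmic Weil height.

\begin{theorem}[see Corollary \ref{products}]\label{intro1}
Assume that for some $\lambda>1$ and $c>0$ we have
\[
h(\alpha_n)=O(\lambda^n)\qquad\text{and}\qquad \|A(\alpha_n)-1\|\le \exp(-c\lambda^n)
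\]
for large $n$. Then the ideal of algebraic relations over $k$ among the entries of
\[
\Pi=A(\alpha_0)A(\alpha_1)A(\alpha_2)\cdots
\]
is stable under left multiplication by $G^\circ(k)$. In particular, $\trdeg_k k(\Pi)\ge\dim G$.
\end{theorem}

The orbit is not assumed to converge, and $\Pi$ need not be the value of a power series. As far as we know, no algebraic independence theorem of this kind was available without a fixed point. Theorem \ref{intro1} is a case of our main result, Theorem \ref{main}, which applies to all solutions having an asymptotic expansion along the orbit. Power series solutions are of this type, and for them the same method determines all relations.

\begin{theorem}[see Theorem \ref{lifting}]\label{intro2}
Assume that $h(\alpha_n)=O(\lambda^n)$, and that for large $n$ the point $\alpha_n$ lies within distance $\exp(-c\lambda^n)$ of a smooth fixed point $o\in X(K)$ of $\varphi$. Let $f$ be a solution of \eqref{system} in convergent power series at $o$ with coefficients in $K$. Then
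\[
\trdeg_k k(f(\alpha))=\trdeg_{k(X)}k(X)(f).
\]
If the extension $k(X)(f)|k(X)$ is regular, every algebraic relation over $k$ among the values is the specialization at $\alpha$ of a relation among the functions.
\end{theorem}

For $\varphi(z)=z^q$ this recovers the theorems quoted at the beginning and, in positive characteristic, that of Fernandes \cite{Fe}. For monomial maps and admissible points see \cite{AF20} and \cite{Br}.

Here is an elementary consequence of Theorem \ref{intro1}. Let $x_{n+r}=P(x_n,\dots,x_{n+r-1})$ be a recurrence of any order, where $P$ is a polynomial of degree at least $2$ with nonnegative integer coefficients and the initial terms are integers $\geq 2$. Then $\sum 1/x_n$ is transcendental unless the series telescopes (Corollary \ref{recurrences}). In Section 7 we also find all algebraic relations among the sums $\sum R(x_n)$ over an escaping orbit of a H\'enon map.

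The proofs have two ingredients. The first, in Section 2, is an abstract form of Mahler's method: in a suitable ultrapower, sequences having asymptotic expansions are algebraically disjoint from sequences of algebraic numbers of comparable height. The expansions may be taken in any filtered algebra of polynomial growth. This lets us replace local coordinates at a fixed point by the iterates of finitely many rational functions. The second ingredient, in Section 3, is that the Galois group acts on the Zariski closure of the partial products of the matrices $A(\alpha_n)$. The two are combined in Sections 4 and 5.

Several ideas come from earlier work. Building the auxiliary polynomial on the closure of the partial products goes back to \cite{LvdP} and is central in \cite{AF20} and \cite{AF23}. The link between this closure and the Galois group is modelled on the use of sequence rings by van der Put and Singer \cite{vdPS}. For a single power series, statements akin to Theorem \ref{disjoint} were proved by Corvaja--Zannier \cite{CZ} and Xie \cite{Xie}. Ultrapowers with normalized heights are basic examples of globally valued fields \cite{GVF}.

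\section{An abstract form of Mahler's method}

Throughout, $K$ is a global field, $k$ an algebraic closure, and $C$ the completion of $k$ for an absolute value $|\cdot|$ above a place of $K$. For a tuple $x\in K^r$ we write $h(x)$ for the logarithmic height of $(1:x)$, normalized so that Liouville's inequality reads
\begin{equation}\label{liouville}
\bigl|\log|x|\bigr|\le h(x)\qquad (x\in K^\times).
\end{equation}
If $Q$ is a fixed tuple of polynomials over $K$ in groups of variables $x_1,\dots,x_s$, of degree at most $d_i$ in $x_i$, then
\begin{equation}\label{heights}
h(Q(x_1,\dots,x_s))\le d_1h(x_1)+\dots+d_sh(x_s)+O(1).
\end{equation}

Fix positive real numbers $w_n\to\infty$ and a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. For a sequence $x=(x_n)$ in $C$ put
\[
\nu(x)=\lim_{\mathcal U}\frac{-\log|x_n|}{w_n}\in[-\infty,+\infty].
\]
The sequences with $\nu>-\infty$ form a ring in which those with $\nu=+\infty$ form a maximal ideal. The quotient $\Omega$ is a field with real valuation $\nu$. It contains $C$ as the field of constant sequences.

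For a sequence $x=(x_n)$ in $K^r$ put $\eta(x)=\lim_{\mathcal U}h(x_n)/w_n$. The sequences in $K$ with $\eta<\infty$ map onto a subfield $L\subset\Omega$. By \eqref{liouville}, such a sequence maps to zero only if $x_n=0$ for $\mathcal U$-almost all $n$. Hence $\eta$ is well defined on tuples from $L$, and
\begin{equation}\label{liouville2}
|\nu(x)|\le\eta(x)\qquad(x\in L^\times).
\end{equation}
For a finite-dimensional $K$-subspace $U\subset L$ we let $\eta(U)$ be the value of $\eta$ on a basis. By \eqref{heights} this does not depend on the basis, and $\eta(x)\le\eta(U)$ for $x\in U$.

\begin{definition}
A \emph{moderate filtration} is an increasing family $(U_t)_{t\ge0}$ of finite-dimensional $K$-subspaces of $L$ such that $1\in U_0$, $U_sU_t\subset U_{s+t}$ and, as $t\to\infty$,
\[
\dim U_t\le t^{O(1)},\qquad \eta(U_t)\le t^{1+o(1)}.
\]
Given such a filtration, $\widehat U$ denotes the set of $f\in\Omega$ with the following property: there is a constant $B$ such that for every integer $t\ge1$ some $f^{(t)}\in U_{Bt}$ satisfies $\nu(f-f^{(t)})\ge t$.
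\end{definition}

\begin{lemma}\label{truncation}
Given $f_1,\dots,f_r\in\widehat U$, there is a constant $B$ with the following property. For all integers $D,T\ge1$ and every polynomial $Q$ over $K$ of degree at most $D$, some $q\in U_{B(T+D)}$ satisfies $\nu(Q(f_1,\dots,f_r)-q)\ge T$. In particular, $\widehat U$ is a ring.
\end{lemma}

\begin{proof}
Put $g_{i0}=f_i^{(1)}$ and $g_{ij}=f_i^{(j+1)}-f_i^{(j)}$ for $j\ge1$. Then $\sum_jg_{ij}$ converges to $f_i$, and for suitable constants $B_0,b\geq 0$ we have $g_{ij}\in U_{B_0(j+1)}$ and $\nu(g_{ij})\ge j-b$. A monomial of degree $e\le D$ in the $f_i$ is a convergent sum of products $g_{i_1j_1}\cdots g_{i_ej_e}$. Those with $j_1+\dots+j_e\ge T+bD$ have valuation at least $T$. The others are finite in number and lie in $U_{B_0(T+bD+D)}$.
\end{proof}

\begin{theorem}\label{disjoint}
Let $(U_t)$ be a moderate filtration, and let $F\subset L$ be the field it generates. Then elements of $L$ that are algebraically independent over $F$ remain so over the fraction field of $\widehat U$.
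\end{theorem}

\begin{proof}
Let $y=(y_1,\dots,y_r)\in L^r$ be algebraically independent over $F$. Assume that $R(y)=0$ for a nonzero polynomial $R$ over $\widehat U$, of total degree $\delta$. As $K$ is infinite, after a $K$-linear change of the $y_i$ we may assume that the coefficient $a$ of $y_r^\delta$ in $R$ is nonzero. The relation then expresses $ay_r^\delta$ through monomials of total degree at most $\delta$ and of smaller degree in $y_r$. Given an integer $D\geq 1$, we apply this $D$ times and obtain, for each multi-index $I$ with $|I|\le D$, an identity
\[
a^Dy^I=\sum_J c_{IJ}\,y^J .
\]
Here $J$ runs over the multi-indices with $|J|\le D$ and $J_r<\delta$, and the $c_{IJ}$ are polynomials over $\mathbb Z$ of degree at most $D$ in the coefficients of $R$. There are at least $D^r/r!$ indices $I$ and at most $\delta(D+1)^{r-1}$ indices $J$.

Put
\[
\kappa=\limsup_{t\to\infty}\frac{\log\dim U_t}{\log t},\qquad \varepsilon=\frac1{2\kappa+4},\qquad T=\lceil D^{1+\varepsilon}\rceil .
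\]
By Lemma \ref{truncation} there are $c'_{IJ}\in U_{2BT}$ with $\nu(c_{IJ}-c'_{IJ})\ge T$, where $B$ is independent of $D$. Let $D$ tend to infinity through integers with $\dim U_D\ge D^{\kappa-\varepsilon}$. For large such $D$,
\[
\dim U_{(2B+1)T}\le D^{(1+\varepsilon)\kappa+\varepsilon}\le D^{1/2}\dim U_D .
\]
Consider the equations
\[
\sum_I p_I\,c'_{IJ}=0\quad\text{for all }J
\]
in unknowns $p_I\in U_D$. Their left-hand sides lie in $U_{(2B+1)T}$, so for large $D$ they form a $K$-linear system with more unknowns than equations. Choose a nonzero solution and put $\pi=\sum_Ip_Iy^I\in L$.

Since the $y_i$ are algebraically independent over $F$, we have $\pi\ne0$. Thus \eqref{heights} and \eqref{liouville2} give
\[
\nu(\pi)\le\eta(\pi)\le\eta(U_D)+D\eta(y)\le D^{1+o(1)}.
\]
On the other hand $a^D\pi=\sum_{I,J}p_I(c_{IJ}-c'_{IJ})y^J$, whence
\[
\nu(\pi)\ge T-\eta(U_D)-D\eta(y)-D\nu(a)\ge D^{1+\varepsilon}-D^{1+o(1)}.
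\]
For large $D$ these bounds are contradictory.
\end{proof}

\section{Difference modules along an orbit}

From now on $X$ is a geometrically integral affine variety of positive dimension over $K$, embedded in an affine space, and $\varphi$ is a rational self-map of $X$ over $K$. We fix $\alpha=\alpha_0\in X(K)$, and \emph{assume that $\varphi$ is defined at each point $\alpha_n=\varphi^n(\alpha)$ and that these points are Zariski dense}. Then $\varphi$ is dominant, and every dense open subset of $X$ contains infinitely many $\alpha_n$. Affineness is no restriction for quasi-projective varieties, since over a finite extension of $K$ there is a hyperplane missing all $K$-points.

The map $\sigma(g)=g\circ\varphi$ makes $k(X)$ a difference field. Its field of constants is $k$. Indeed, if $\sigma(g)=g$ and $g$ is regular at $\alpha_{n+1}$, then $g$ is regular at $\alpha_n$ with the same value. As $g$ is regular at infinitely many $\alpha_n$, it is constant on the orbit.

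Fix $A\in\GL_m(K(X))$ such that $A$ and $A^{-1}$ are regular at all $\alpha_n$, and put
\[
A_n=A(\alpha_0)A(\alpha_1)\cdots A(\alpha_{n-1}).
\]
The difference module $M$ of \eqref{system} is the space of row vectors $k(X)^m$ with the semilinear map $\Sigma(\ell)=\sigma(\ell)A^{-1}$. By a \emph{construction} on $M$ we mean a module obtained from it by duals, direct sums, tensor products and symmetric powers. A construction has a standard basis, in which its matrix is again regular and invertible along the orbit. The subquotients of constructions form a rigid abelian $k$-linear tensor category $\langle M\rangle_\otimes$ (\cite{NS}, Proposition 7.1).

\begin{lemma}\label{regular}
Let $N\subset M$ be a difference submodule. The corresponding rational map from $X$ to a Grassmannian is defined at every $\alpha_n$, and $N(\alpha_n)=N(\alpha)A_n$. The analogous statement holds in every construction on $M$.
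\end{lemma}

\begin{proof}
By dimension, $\Sigma(N)$ spans $N$. Hence $N(x)=N(\varphi(x))A(x)^{-1}$ as rational maps. So if $N$ is defined at $\alpha_{n+1}$, it is defined at $\alpha_n$, and $N(\alpha_{n+1})=N(\alpha_n)A(\alpha_n)$. But $N$ is defined at infinitely many $\alpha_n$.
\end{proof}

\begin{proposition}
The rule $\omega(N_1/N_2)=N_1(\alpha)/N_2(\alpha)$, for submodules $N_2\subset N_1$ of a construction, defines a $k$-valued fibre functor on $\langle M\rangle_\otimes$.
\end{proposition}

\begin{proof}
By the lemma, $N_1$ and $N_2$ extend to subbundles of a trivial bundle over an open set containing the orbit. The stalk of the quotient at $\alpha_n$ is a free module $\Lambda_n\subset N_1/N_2$ over the local ring, and it is generated by $\Sigma(\Lambda_{n+1})$. A morphism between two subquotients extends to the bundles over a dense open set, so it respects the lattices $\Lambda_n$ for infinitely many $n$. As it commutes with $\Sigma$, it respects $\Lambda_0$. Thus $\omega$ is independent of the presentation and functorial. Exactness and compatibility with tensor products follow from the same properties of fibres of vector bundles.
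\end{proof}

The \emph{Galois group} of the system is $G=\underline{\Aut}^\otimes(\omega)$. We view it as a subgroup of $\GL_m$ through its action on the column vectors $\omega(M^\vee)=k^m$. Since $k$ is algebraically closed, $G$ is isomorphic to the Galois group scheme of (\cite{NS}, Section 7). In positive characteristic it may be non-reduced, but we shall only use its $k$-points.

\begin{proposition}\label{closure}
Let $Z\subset X\times\mathbb A^{m^2}$ be the Zariski closure over $k$ of the points $(\alpha_n,A_n)$. The generic fibre of $Z\to X$ is stable under left multiplication by $G(k)$.
\end{proposition}

\begin{proof}
Let $Y$ be a matrix of indeterminates. The ideal $I\subset k(X)[Y]$ of the generic fibre consists of those $P$ for which $P(\alpha_n,A_n)=0$ whenever $\alpha_n$ lies in a certain dense open set depending on $P$. The operator
\[
(\Sigma P)(x,Y)=P(\varphi(x),YA(x))
\]
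identifies $k(X)[Y]$ with the symmetric algebra of $(M^\vee)^{\oplus m}$, and $g\in G(k)$ acts on the fibre $k[Y]$ by $Q(Y)\mapsto Q(Yg)$. Since $(\Sigma P)(\alpha_n,A_n)=P(\alpha_{n+1},A_{n+1})$, the elements of $I$ of degree at most $D$ form a difference submodule $I_D$. Lemma \ref{regular} gives
\begin{equation}\label{transport}
I_D(\alpha)=\{Q(YA_n):\ Q\in I_D(\alpha_n)\}\qquad\text{for all }n.
\end{equation}

Choose $n$ so that a basis of $I_D$ specializes at $\alpha_n$ to a basis of $I_D(\alpha_n)$ vanishing at $A_n$. By \eqref{transport}, the elements of $I_D(\alpha)$ vanish at the identity matrix. As $I_D(\alpha)=\omega(I_D)$ is $G$-stable, they vanish at every $g\in G(k)$. By \eqref{transport} again, the elements of $I_D(\alpha_n)$ vanish at $gA_n$ for all $n$. Therefore $P\in I$ implies $P(x,gY)\in I$.
\end{proof}

\section{Expandable solutions}

We keep the notation of the previous section, and \emph{assume from now on that}
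\begin{equation}\label{growth}
h(\alpha_n)=O(w_n),\qquad\text{where}\quad w_n>0\quad\text{and}\quad w_{n+1}/w_n\to\lambda>1.
\end{equation}
Typical choices are $w_n=\lambda^n$ and $w_n=(n+1)^a\lambda^n$. If $u\in K(X)$ is regular along the orbit, then $h(u(\alpha_n))=O(w_n)$, because finitely many expressions of $u$ as a quotient of polynomials cover its domain of definition. As $w_0+\dots+w_{n-1}=O(w_n)$, it follows that
\begin{equation}\label{heightAn}
h(A_n)=O(w_n).
\end{equation}

Let $u=(u_1,\dots,u_r)$ be functions in $K(X)$ that are regular along the orbit. Give $\sigma^j(u_i)$ the weight $\lambda^j$, and let $U_t(u)\subset K(X)$ be the $K$-span of the monomials of weight at most $t$ in the $\sigma^j(u_i)$, $j\ge 0$.

\begin{definition}
A \emph{solution along the orbit} is a sequence of column vectors $f_n\in C^m$ with $f_n=A(\alpha_n)f_{n+1}$. It is \emph{expandable} if there are a tuple $u$ as above and a constant $B$ such that for every integer $t\ge1$ some $Q_t\in U_{Bt}(u)^m$ satisfies
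\[
\|f_n-Q_t(\alpha_n)\|\le \exp(-tw_n)\qquad\text{for all large }n.
\]
\end{definition}

We now choose the ultrafilter. Let $Z'$ be an irreducible component of the variety $Z$ of Proposition \ref{closure} that dominates $X$. The points $(\alpha_n,A_n)$ lying on $Z'$ are dense in it, so $Z'$ is defined over $K$. As $V$ runs over the dense open subsets of $Z'$, the sets $\{n:(\alpha_n,A_n)\in V\}$ are infinite and stable under finite intersections. Let $\mathcal U$ be a nonprincipal ultrafilter containing them, and form the fields $L\subset\Omega$ of Section 2.

By \eqref{growth} and \eqref{heightAn}, evaluation at the points $(\alpha_n,A_n)$ embeds $K(Z')$ in $L$. Hence it embeds $k(Z')=k\otimes_KK(Z')$ in $\Omega$. In particular $F:=K(X)$ becomes a subfield of $L$. The sequence $(A_n)$ defines a matrix $\mathbf Y\in\GL_m(L)$, which is a generic point over $k(X)$ of the generic fibre of $Z'$.

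\begin{lemma}\label{moderate}
The spaces $U_t(u)\subset F\subset L$ form a moderate filtration.
\end{lemma}

\begin{proof}
Let $t\geq 1$ be an integer and put $J=\lfloor\log t/\log\lambda\rfloor$. A monomial of weight at most $t$ involves only the tuples $\sigma^j(u)$ with $j\le J$, and has degree at most $t\lambda^{-j}$ in $\sigma^j(u)$. Since $h(u(\alpha_{n+j}))=O(w_{n+j})$, we have $\eta(\sigma^j(u))\le B_1\lambda^j$ with $B_1$ independent of $j$. So \eqref{heights} gives
\[
\eta(U_t(u))\le B_1t(J+1)=O(t\log t).
\]

Write each of the tuples $\varphi$ and $u$ as quotients of polynomials of degree at most $b$ with a common denominator. As $\varphi$ is dominant, substitution gives such an expression for $\sigma^j(u)$, of degree at most $b^{j+1}$ and with a denominator $q_j$ that is not identically zero on $X$. Multiplication by $(q_0\cdots q_J)^t$ embeds $U_t(u)$ in the space of polynomial functions on $X$ of degree at most $t(J+1)b^{J+1}=t^{O(1)}$. This space has dimension $t^{O(1)}$.
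\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $(f_n)$ be an expandable solution. If $P\in k[T_1,\dots,T_m]$ vanishes at $f_0$, then it vanishes at $gf_0$ for all $g\in G^\circ(k)$. Consequently,
\[
\trdeg_kk(f_0)\ge\dim\,(G\cdot f_0).
\]
\end{theorem}

\begin{proof}
Adjoin the coordinate functions of $X$ to the tuple $u$, so that the filtration $U_t(u)$ generates $F$. The sequence $(f_n)$ defines a vector $\mathbf f\in\widehat U^m$, and the identities $f_0=A_nf_n$ become
\begin{equation}\label{basic}
f_0=\mathbf Y\mathbf f\qquad\text{in }\Omega^m.
\end{equation}
Let $E$ be the algebraic closure of $F(\mathbf f)$ in an algebraic closure of $\Omega$; it contains $k(X)$. By Lemma \ref{moderate} and Theorem \ref{disjoint},
\[
\trdeg_EE(\mathbf Y)=\trdeg_FF(\mathbf Y).
\]
Thus the Zariski closure $W$ of $\mathbf Y$ over $E$ has the same dimension as the generic fibre of $Z'$. It is therefore an irreducible component of the base change to $E$ of that fibre, and hence of the base change of the generic fibre of $Z$.

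By Proposition \ref{closure} the group $G(k)$ permutes the finitely many such components. The stabilizer of $W$ is closed and of finite index, so it contains $G^\circ(k)$.

By \eqref{basic}, the polynomial $P(Y\mathbf f)\in E[Y]$ vanishes at $\mathbf Y$. It then vanishes on $W$, in particular at $g\mathbf Y$ for $g\in G^\circ(k)$. This says that $P(gf_0)=0$ in $\Omega$, and so in the subfield $C$. The inequality follows because $G^\circ(k)$ is Zariski dense in $G^\circ(C)$.
\end{proof}

\begin{corollary}\label{products}
Assume that $\|A(\alpha_n)-1\|\le\exp(-cw_n)$ for some $c>0$ and all large $n$, and put $\Pi=\lim A_n$. Then the ideal of relations over $k$ among the entries of $\Pi$ is stable under left multiplication by $G^\circ(k)$, and $\trdeg_kk(\Pi)\ge\dim G$.
\end{corollary}

\begin{proof}
The products $\Pi_n=A(\alpha_n)A(\alpha_{n+1})\cdots$ converge to invertible matrices. Their columns together form a solution for the module $M^{\oplus m}$, whose Galois group is $G$ acting diagonally. Given $t$, let $J\geq 1$ be minimal with $c\lambda^J\ge2t$. For large $n$ we have
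\[
\|\Pi_n-A(\alpha_n)\cdots A(\alpha_{n+J-1})\|=O\bigl(\exp(-cw_{n+J})\bigr),
\]
which is eventually below $\exp(-tw_n)$. If $u$ is the tuple of entries of $A$, the entries of $A\,\sigma(A)\cdots\sigma^{J-1}(A)$ have weight $1+\lambda+\dots+\lambda^{J-1}=O(t)$. So the solution is expandable, and the theorem applies.
\end{proof}

\begin{remark}\hfill

\noindent (1) The inequality can be strict. Take $\varphi(z,s)=(z^2,s+z)$, $\alpha=(1/2,0)$ and $A=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$. Then $G$ is trivial because $z=\sigma(s)-s$, yet the entry $\sum2^{-2^n}$ of $\Pi$ is transcendental. The theorem detects this once the coordinate $s$ is omitted.

\noindent (2) The proof needs convergence and heights to be governed by the same exponentially growing sequence $w_n$. It does not apply to $q$-difference equations, where the heights grow polynomially. Nor does it apply to orbits of a rational map of the line attracted by a fixed point whose local degree is smaller than the degree of the map.
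\end{remark}

\section{Power series solutions}

We next specialize to the traditional setting. Let $o\in X(K)$ be a smooth point at which $\varphi$ is defined, with $\varphi(o)=o$. Choose local parameters $z=(z_1,\dots,z_d)$ at $o$ that are regular on $X$. In addition to \eqref{growth}, assume that
\[
\alpha_n\to o\qquad\text{and}\qquad\|z(\alpha_n)\|\le\exp(-cw_n)
\]
for some $c>0$ and all large $n$. Let $K\{z\}$ be the ring of power series over $K$ that converge near the origin of $C^d$. It contains the local ring of $X$ at $o$. If $g\in K\{z\}$ has order at least $T$, then $g(\alpha_n)=O(\exp(-cTw_n))$. Truncating Taylor series, we see that $g\mapsto(g(\alpha_n))$ defines a homomorphism $K\{z\}\to\widehat U$, provided the tuple $u$ contains $z$.

The following lemma takes the place of a vanishing theorem. Its proof is close to that of Xie's algebraicity criteria \cite{Xie}.

\begin{lemma}\label{injective}
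The homomorphism $K\{z\}\to\Omega$ is injective.
\end{lemma}

\begin{proof}
Let $g\ne0$ be in the kernel, and let $\mathfrak m$ be the maximal ideal of $K[[z]]$. The quotient $K[[z]]/(g,\mathfrak m^T)$ has dimension $O(T^{d-1})$. Fix an integer $b>\eta(z)/c$ and put $T=bD$. For large $D$ there is then a nonzero polynomial $P\in K[z]$ of degree at most $D$ with $P=gq+r$, where $q$ is a polynomial and $r\in\mathfrak m^T$. The series $r$ converges, so $\nu(P)\ge cT>D\eta(z)\ge\eta(P)$. As $P$ is a nonzero element of $F\subset L$, this contradicts \eqref{liouville2}.
\end{proof}

Let $f\in K\{z\}^m$ satisfy \eqref{system}. For large $n$ the vector $f(\alpha_n)$ is defined, and $f(\alpha):=A_nf(\alpha_n)$ does not depend on $n$. Let $\mathfrak a\subset k(X)[T_1,\dots,T_m]$ be the ideal of relations of $f$. Denote by $\mathfrak a(\alpha)$ the ideal of specializations at $\alpha$ of those elements of $\mathfrak a$ whose coefficients are regular there. Finally, let $\mathfrak b\subset k[T_1,\dots,T_m]$ be the ideal of relations of $f(\alpha)$.

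\begin{theorem}\label{lifting}
We have $\mathfrak a(\alpha)\subset\mathfrak b$ and $\trdeg_kk(f(\alpha))=\trdeg_{k(X)}k(X)(f)$. If the extension $k(X)(f)|k(X)$ is regular, then $\mathfrak a(\alpha)=\mathfrak b$.
\end{theorem}

\begin{proof}
After enlarging $K$, we may assume that $\mathfrak b$ is generated over $K$. Note also that $k(X)(f)=k\otimes_KF(f)$, since $K[[z]]$ and $k$ are linearly disjoint over $K$. We use a subscript $D$ for elements of degree at most $D$, and let $H(D)$ and $H'(D)$ be the codimensions of $\mathfrak a_D$ and $\mathfrak b_D$ among such polynomials.

The ring $k(X)[T]$ is the symmetric algebra of $M$, with $(\Sigma P)(x,T)=P(\varphi(x),A(x)^{-1}T)$, and $\mathfrak a_D$ is a difference submodule. For some large $n$, a basis of $\mathfrak a_D$ specializes to a basis of $\mathfrak a_D(\alpha_n)$ vanishing at $f(\alpha_n)$. By Lemma \ref{regular} the elements of $\mathfrak a_D(\alpha)$ then vanish at $A_nf(\alpha_n)=f(\alpha)$. Hence $\mathfrak a_D(\alpha)\subset\mathfrak b_D$ and $H'(D)\le H(D)$. In particular the transcendence degree of the values is at most that of the functions.

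By Lemma \ref{injective} we may identify $F(f)$ with the subfield $F(\mathbf f)$ of $\Omega$. Theorem \ref{disjoint} and the relation $f(\alpha)=\mathbf Y\mathbf f$ give the opposite inequality:
\[
\trdeg_KK(f(\alpha))\ge\trdeg_LL(f(\alpha))=\trdeg_LL(\mathbf f)=\trdeg_FF(f).
\]

Assume now that $k(X)(f)|k(X)$ is regular; then so is $F(f)|F$. A regular extension that is algebraically disjoint from another extension is linearly disjoint from it (\cite{La}, Chapter VIII, Theorem 4.12). So the monomials of degree at most $D$ in $\mathbf f$ span an $L$-vector space of dimension $H(D)$. The monomials of degree at most $D$ in $f(\alpha)=\mathbf Y\mathbf f$ span the same space. Therefore $H'(D)\ge H(D)$, and $\mathfrak a_D(\alpha)=\mathfrak b_D$.
\end{proof}

\begin{remark}
In the regular case the theorem says that $\omega$ sends the difference algebra $k(X)[f]$ to the algebra of numbers $k[f(\alpha)]$, which thus carries an action of $G$. For $\varphi(z)=z^q$ in characteristic $0$ regularity always holds (see \cite{AF17}), and we recover (\cite{NS}, Corollary 7.7) without appealing to Nishioka's theorem.
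\end{remark}

\section{Sums and products}

In the rest of the paper $K$ is a number field, so that $k=\overline{\mathbb Q}$. We return to the assumptions of Section 4, with no fixed point. For commutative Galois groups, Corollary \ref{products} takes the following form.

\begin{proposition}\label{sums}
Let $u_1,\dots,u_r,v_1,\dots,v_s\in K(X)$ be regular along the orbit, with the $v_j$ nonzero at every $\alpha_n$. Assume that $|u_i(\alpha_n)|$ and $|v_j(\alpha_n)-1|$ are at most $\exp(-cw_n)$ for some $c>0$ and all large $n$. If the numbers
\[
\sum_{n\ge0}u_i(\alpha_n)\quad(1\le i\le r),\qquad\prod_{n\ge0}v_j(\alpha_n)\quad(1\le j\le s)
\]
are algebraically dependent, then one of the following holds.
\begin{enumerate}
\item $\sum c_iu_i=\sigma(g)-g$ for some $g\in k(X)$ and some $c_i\in k$, not all zero.
\item $\prod v_j^{e_j}=\sigma(g)/g$ for some $g\in k(X)^\times$ and some $e_j\in\mathbb Z$, not all zero.
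\end{enumerate}
\end{proposition}

\begin{proof}
Let $A$ be block diagonal with blocks $\left(\begin{smallmatrix}1&u_i\\0&1\end{smallmatrix}\right)$ and $(v_j)$. Then $G\subset\mathbb G_a^r\times\mathbb G_m^s$, and the given numbers generate $k(\Pi)$. If they are dependent, $G$ is a proper subgroup by Corollary \ref{products}. Being the product of its unipotent and semisimple parts, $G$ lies in the kernel of a nonzero linear form $(c_i)$ on $\mathbb G_a^r$ or of a nontrivial character $(e_j)$ of $\mathbb G_m^s$. In the first case $G$ acts trivially on the fibre of the object of $\langle M\rangle_\otimes$ with matrix $\left(\begin{smallmatrix}1&\sum c_iu_i\\0&1\end{smallmatrix}\right)$. By Tannakian duality this object is trivial, so the extension splits, which is (1). In the second case the rank one object with matrix $\prod v_j^{e_j}$ is trivial, which is (2).
\end{proof}

\begin{corollary}\label{recurrences}
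Let $P$ and $Q$ be polynomials in $r$ variables with nonnegative integer coefficients, with $\deg P\ge2$ and $\deg Q\ge1$. Given integers $x_0,\dots,x_{r-1}\ge2$, put $x_{n+r}=P(x_n,\dots,x_{n+r-1})$. Then the number
\[
\sum_{n\ge0}\frac1{Q(x_n,\dots,x_{n+r-1})}
\]
is transcendental, unless the series telescopes in the following sense: there is a rational function $g$ over $\overline{\mathbb Q}$ such that the sum over $n<N$ equals $g(x_N,\dots,x_{N+r-1})$ for all $N$ in an infinite arithmetic progression.
\end{corollary}

\begin{proof}
Put $\psi(t)=\max_I\sum_{j<r}I_jt^j$, where $I$ runs over the exponents of the monomials of $P$. Since $\psi(1)\ge2$ and $\psi(t)<t^r$ for large $t$, there is $\lambda>1$ with $\psi(\lambda)=\lambda^r$. We have
\[
0\le\log x_{n+r}-\max_I\sum_{j<r}I_j\log x_{n+j}\le\log P(1,\dots,1).
\]
The first inequality gives $\log x_n\ge c\lambda^n$ by induction. By the second, the maximum of $\lambda^{-j}\log x_j$ over $j<n+r$ increases by $O(\lambda^{-n})$ when $n$ increases by one. So $\log x_n=O(\lambda^n)$.

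The points $\beta_n=(x_n,\dots,x_{n+r-1})$ form an infinite orbit of a polynomial self-map $\Phi$ of $\mathbb A^r$. The Zariski closures of the tails of this orbit stabilize to a set $X'$ without isolated points, and $\Phi(X')$ is dense in $X'$. So $\Phi$ permutes the components of $X'$, and some iterate $\varphi=\Phi^e$ preserves each of them. A tail is a union of $e$ orbits of $\varphi$, each contained in one component. Hence some $\beta_{n_0}$ has a $\varphi$-orbit that is dense in a component $X$.

Apply Proposition \ref{sums} to this orbit, with $w_n=\lambda^{en}$ and $u=\sum_{j<e}1/(Q\circ\Phi^j)$. If the sum is algebraic, then $u=\sigma(g)-g$ on $X$. As in Lemma \ref{regular}, this equation makes $g$ regular along the orbit. Thus for $N=n_0+en$ the partial sum equals $g(\beta_N)$ up to an algebraic constant, which we absorb into $g$.
\end{proof}

The exception does occur. The Fibonacci numbers $x_n=F_{2^{n+2}}$ satisfy $x_{n+2}=x_{n+1}(5x_n^2+2)$, and $\sum_{n\geq 0} 1/F_{2^n}=(7-\sqrt5)/2$ is a well-known telescoping series.

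\section{Two examples}

We close with two cases where telescoping can be excluded. In both we take $C=\mathbb C$.

\begin{example}
Let $p\in k[T]$ have degree $d\ge2$, let $a\in k^\times$, and let $(x_n)_{n\geq 0}$ be an unbounded sequence of algebraic numbers with
\[
x_{n+2}=p(x_{n+1})-ax_n .
\]
Let $R_1,\dots,R_r\in k(T)$ vanish at infinity and have no pole at any $x_n$. We claim that \emph{if the $R_i$ are linearly independent over $k$, then the numbers $\sum_nR_i(x_n)$ are algebraically independent.}

The points $\alpha_n=(x_n,x_{n+1})$ form an orbit of the H\'enon map $\varphi(x,y)=(y,p(y)-ax)$, so $h(\alpha_n)=O(d^n)$. We use two standard facts from \cite{BS}: an unbounded forward orbit satisfies $\log|x_n|\ge cd^n$ for large $n$, and $\varphi$ leaves no algebraic curve invariant. By the second, the orbit is Zariski dense. In view of Proposition \ref{sums}, it remains to see that $R(x)=\sigma(g)-g$ is impossible for a nonzero $R$ vanishing at infinity.

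Let $b$ be a pole of $R$. As $\varphi$ is a polynomial automorphism, the polynomial $\sigma^j(x)-b$ is irreducible for every $j\in\mathbb Z$, and defines a curve $C_j$. It equals $y-b$ for $j=1$, and has degree at least $2$ for $j\ne0,1$. So $C_0$ is the only vertical line among the $C_j$, and it follows that these curves are distinct. The function $R(x)$ has a pole along $C_0$ and along no other $C_j$. Thus $g$ must have a pole along some of these curves. If $i$ and $j$ are the least and the greatest of their indices, then $\sigma(g)-g$ has poles along both $C_i$ and $C_{j+1}$, a contradiction.
\end{example}

\begin{example}
Let $x_n/y_n$ be the fractions $\frac11,\frac21,\frac52,\frac{29}{10},\frac{941}{290},\dots$ obtained by iterating $t\mapsto t+1/t$. Thus $(x_n,y_n)$ is the orbit of $(1,1)$ under
\[
\varphi(x,y)=(x^2+y^2,\,xy).
\]
We claim that \emph{the numbers}
\[
\sum_{n\ge0}\frac1{x_n^{\,a}\,y_n^{\,b}}\qquad(a,b\in\mathbb Z_{\ge0},\ a+b\text{ odd})
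\]
\emph{are algebraically independent.} Here the orbit approaches its limit in $\mathbb P^2$ only at the rate $n^{-1/2}$, far more slowly than Section 5 would require.

The ratio $t_n=x_n/y_n$ tends to infinity and is at most $n+1$. From $y_{n+1}\ge y_n^2$ and $x_{n+1}\le2x_n^2$ we see that $\log x_n$ and $\log y_n$ have exact order $w_n=2^n$. A nonzero polynomial in $x$ and $y$ can be written as $\sum_jH_j(t)y^j$ with $t=x/y$ and polynomials $H_j$, and its top term dominates along the orbit. Hence the orbit is Zariski dense.

A nontrivial linear combination of the functions $x^{-a}y^{-b}$ is a nonzero finite sum $u=\sum_{e}u_e(t)y^{-e}$ over odd $e>0$. Assume that $u=\sigma(g)-g$, and expand $g=\sum_ig_i(t)y^{-i}$ in $k(t)((y^{-1}))$. As $\sigma(y)=ty^2$ and $\sigma$ preserves $k(t)$, comparing coefficients gives
\[
g_e=-u_e\quad(e>0\text{ odd}),\qquad g_{2i}=t^{-i}\sigma(g_i).
\]
So for $i>0$ we have $g_i\ne0$ exactly when $i=2^je$ with $u_e\ne0$. This set of indices is infinite and has unbounded gaps. That is impossible, since the coefficients of a rational function of $y$ satisfy a linear recurrence over $k(t)$. The claim now follows from Proposition \ref{sums}.
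\end{example}

\end{document}
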